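\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Infinitely many channels]{Absolutely continuous spectrum with infinitely many channels}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
I prove Denisov-Rakhmanov type theorems in arbitrary dimension and for nonlocal operators. A bounded potential on a half infinite tube must tend weakly to zero if it creates no negative essential spectrum and does not lower the multiplicity of the absolutely continuous spectrum. On a manifold of bounded geometry, the Weyl coefficient of this multiplicity is at most the linear growth rate of the volume, and in the extremal case the manifold is asymptotically cylindrical. For difference operators of infinite range, I obtain the sharp Deift-Simon bound and analyze the case of equality. The proofs turn absolutely continuous spectrum into a steady current and use no Weyl functions. They also extend the theorems of Last-Simon and Remling on limit points to general self-adjoint operators with trace class current.
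\end{abstract}
\maketitle

\section{Introduction}
The absolutely continuous part of a self-adjoint operator $H$ on a separable Hilbert space is unitarily equivalent to multiplication by $E$ in
\begin{equation}
\label{mult}
\bigoplus_{l\ge 1} L^2(\{E\in\R : \mu(E)\ge l\}) ,
\end{equation}
for an almost everywhere unique function $\mu:\R\to\{0,1,\ldots,\infty\}$. We call $\mu$ the \textit{multiplicity }of $H$. It counts the channels along which a wave of energy $E$ can escape to infinity.

For a half line operator of order $2$, $\mu$ is the characteristic function of a set $\Sigma_{ac}$, and this set has a strong influence on the coefficients. It can only grow when we pass to a limit point under the shift (Last-Simon \cite{LS}), and all limit points are reflectionless on it (Remling \cite{Remac,Remcont}). If $\Sigma_{ac}$ and the essential spectrum are those of the free operator, then the coefficients approach the free ones (Rakhmanov \cite{Rak}, Denisov \cite{Den1,Den2}). In \cite{RemR}, Remling traced the first of these facts back to the semicontinuity of a generalized reflection coefficient, which is built from the two $m$ functions.

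I want to show that none of this really depends on ordinary differential or difference equations. I begin with three rigidity theorems, which are the main results of this paper. The general statement on limit points will follow.

Let $Y$ be a compact connected Riemannian manifold. If it has a (smooth) boundary, we impose Neumann conditions there. Let $N(E)$ be the number of eigenvalues of $-\Delta_Y$ below $E$, and let $Z(\beta)=\tr e^{\beta\Delta_Y}$. Consider
\begin{equation}
\label{tube}
H=-\Delta+V(x,y) \quad\textrm{on } L^2((0,\infty)\times Y) ,
\end{equation}
with Dirichlet conditions at $x=0$ and an arbitrary real $V\in L^{\infty}$. If $V=0$, then $\mu=N$. We measure the gain in absolutely continuous spectrum by
\[
\delta=\limsup_{\beta\to 0+}\frac{1}{Z(\beta)}\int_{-\infty}^{\infty} (\mu(E)-N(E))e^{-\beta E}\, dE .
\]
\begin{Theorem}[Tubes]
\label{Ttube}
Let $E_0=\min\sigma_{ess}(H)$. Then $\delta\le -E_0$. If equality holds, then $V(\cdot+a,\cdot)\to E_0$ in the weak $*$ sense as $a\to\infty$.

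In particular, if $\sigma_{ess}(H)\subset[0,\infty)$ and $\mu\ge N$ almost everywhere, then $V$ tends weakly to zero at infinity.
\end{Theorem}
Constant potentials give equality. For uniformly continuous $V$, the convergence is of course uniform. If $Y$ is a point, then
\[
\delta=|\Sigma_{ac}\cap(-\infty,0)|-|(0,\infty)\setminus\Sigma_{ac}| ,
\]
and the last statement is the continuous Denisov-Rakhmanov theorem \cite{Den1,Remcont}.

In the second result, the geometry itself is the unknown. Let $M$ be a complete, connected, noncompact Riemannian manifold of dimension $d\ge 2$. We assume \textit{bounded geometry: }the injectivity radius is bounded below, and the curvature tensor and each of its covariant derivatives are bounded. Let $r$ be the distance from a fixed point, and put $A(R)=\vol\{R<r<R+1\}$. With $\mu$ the multiplicity of $H=-\Delta$, define
\[
\alpha=\limsup_{\beta\to 0+}\; (4\pi\beta)^{(d-1)/2}\beta\int_0^{\infty}\mu(E)e^{-\beta E}\, dE .
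\]
If $M$ is a cylinder $[0,\infty)\times Y$ outside a compact set, then $\alpha=\vol Y=\lim A(R)$, by Weyl's law. So $\alpha$ is the area of the cross section, as seen by the absolutely continuous spectrum.
\begin{Theorem}[Manifolds]
\label{Tman}
We always have $\alpha\le\liminf_{R\to\infty}A(R)$. If $A(R)\to\alpha<\infty$, then every pointed $C^{\infty}$ limit of a sequence $(M,x_n)$ with $r(x_n)\to\infty$ is isometric to a product $\R\times Y$, with $Y$ compact.

If we only assume that $\vol\{r<R\}/R\to\alpha<\infty$, then this conclusion holds whenever the $r(x_n)$ avoid a certain set of density zero.
\end{Theorem}
Thus, among manifolds with a given linear volume growth, only the asymptotically cylindrical ones can have the largest possible amount of absolutely continuous spectrum. This is a splitting theorem with no sign condition on the curvature, and no structure of the ends is assumed.

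The third result is about nonlocal operators. Let $\omega(\theta)=\sum\omega_ne^{in\theta}$ be a bounded real function, let $K$ be the operator on $\ell^2(\Z)$ with matrix $(\omega_{n-l})$, and let $P$ be the projection onto $\ell^2(\N_0)$. We assume that $[K,P]$ is trace class. By Peller's theorem \cite{Pel}, this says that $\omega$ is in the Besov space $B^1_{1,1}$; in particular, $\omega$ is absolutely continuous. For a bounded real sequence $V$, let
\begin{equation}
\label{nonloc}
H=PKP+V \quad\textrm{on }\ell^2(\N_0).
\end{equation}
A \textit{limit point }of $V$ is a pointwise limit $W=\lim V(\cdot+a_n)$ with $a_n\to\infty$. In the case of \eqref{tube}, we use the same term for weak $*$ limits.
\begin{Theorem}[Nonlocal operators]
\label{Tnonloc}
For every $V$,
\begin{equation}
\label{DS}
\int_{-\infty}^{\infty}\mu(E)\, dE\le\frac{1}{2}\int_0^{2\pi}|\omega'(\theta)|\, d\theta .
\end{equation}
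Suppose that $\omega'$ is absolutely continuous and $\omega'\not=0$ almost everywhere. Let $q$ be the number of rotations that preserve $\{\omega'>0\}$, up to null sets. Then $q$-periodic potentials give equality in \eqref{DS}. Conversely, if equality holds, then all limit points of $V$ are $q$-periodic, and if $q=1$, then $V(n)$ converges.
\end{Theorem}
For $\omega=2\cos\theta$, \eqref{DS} is the bound $|\Sigma_{ac}|\le 4$ of Deift-Simon \cite{DS} and Poltoratski-Remling \cite{PR}; see also \cite{ShS}. For the fractional Laplacian $\omega=|2\sin(\theta/2)|^{2s}$, we obtain $\int\mu\le 4^s$ for all $s>0$, and if $s>1/2$, then equality forces $V$ to converge.

Let me now describe the general framework.
\begin{Definition}
\label{D1}
A \textit{junction }is a pair $(H,P)$, consisting of a bounded self-adjoint operator and an orthogonal projection, whose \textit{current }$j=i[H,P]$ is trace class. We write $\mu_+$, $\mu_-$ for the multiplicities of the compressions of $H$ to the ranges of $P$ and $P^{\perp}=1-P$.
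\end{Definition}
The operator $H_0=PHP+P^{\perp}HP^{\perp}$ differs from $H$ by a trace class operator. By the Kato-Rosenblum theorem \cite{Yaf}, the wave operators $\Omega_{\pm}=\textrm{s-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}P_{ac}(H_0)$ exist and are complete. Both $S=\Omega_+^*\Omega_-$ and $P$ commute with $H_0$, so they act on the fibers of the absolutely continuous part of $H_0$. There we define reflection and transmission matrices
\[
R_+(E)=PS(E)P,\quad R_-(E)=P^{\perp}S(E)P^{\perp},\quad T(E)=PS(E)P^{\perp} .
\]
The quantity that will matter is the trace norm
\[
\tau(E)=\|T(E)\|_1 .
\]
For Jacobi matrices, $\tau=(1-|R|^2)^{1/2}$, where $R$ is the generalized reflection coefficient of \cite{RemR}; see \cite{BRS,JLP}.
\begin{Proposition}
\label{P1}
We have $\tau\le\mu_{\pm}$. If $\tau(E)=\mu_{\pm}(E)<\infty$, then $R_{\pm}(E)=0$.
\end{Proposition}
\begin{proof}
Since $S(E)$ is unitary, $R_+R_+^*+TT^*=P$ and $R_-^*R_-+T^*T=P^{\perp}$. On the fiber, these projections have ranks $\mu_{\pm}(E)$.
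\end{proof}
\begin{Definition}
\label{D2}
A junction $(H',P')$, with current $j'$, is a \textit{limit at infinity }of a bounded self-adjoint operator $H$ if there are projections $Q_n$ and contractions $J_n$ (from the space of $H'$ to that of $H$) such that:
\begin{enumerate}
\item $Q_nH$ is trace class and $Q_n\to 1$ strongly;
\item $J_n\to 0$ weakly and $HJ_n-J_nH'\to 0$ strongly;
\item $\|\,i[H,1-Q_n]-J_nj'J_n^*\|_1\to 0$.
\end{enumerate}
\end{Definition}
One should think of $Q_n$ as a large bounded region, and of $J_n$ as a translation to its boundary.
\begin{Theorem}[Limit points]
\label{Tlim}
(a) Let $(H_n,P_n)$, $(H,P)$ be junctions with $H_n\to H$ strongly and $\|j_n-j\|_1\to 0$. Then $\tau\ge\liminf\tau_n$ almost everywhere.

(b) If $(H',P')$ is a limit at infinity of an operator with multiplicity $\mu$, then $\tau'\ge\mu$ almost everywhere. Consequently, $\mu'_{\pm}\ge\mu$, and $R'_{\pm}=0$ almost everywhere on $\{\mu'_{\pm}=\mu\}$.
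\end{Theorem}
For Jacobi matrices, part (a) is the main theorem of \cite{RemR}. In that case $\mu'_{\pm}\le 1$, so (b) contains the theorem on reflectionless limit points from \cite{Remac}. In general, a limit point is reflectionless wherever it has not acquired new channels.
\begin{Corollary}
\label{C1}
Let $H$ be as in \eqref{tube} or \eqref{nonloc}, and let $W$ be a limit point of $V$. Then both halves of the two-sided operator with potential $W$ have multiplicity $\mu'_{\pm}\ge\mu$, and $R'_{\pm}=0$ almost everywhere on $\{\mu'_{\pm}=\mu\}$.

In a compact minimal family of two-sided potentials, $\mu_+=\mu_-$ is the same function for all members, and all members are reflectionless.
\end{Corollary}
For tubes, the halves carry Dirichlet conditions, and the reflection matrices are those of the junction $(e^{-H'},\chi_{\{x>0\}})$, evaluated at $e^{-E}$.

The earlier extensions of this theory that I know of concern finitely many channels, all of them open: see \cite{DKS2} for the matrix Denisov-Rakhmanov theorem, and Acharya \cite{Ach} and Carvalho-Freitas \cite{CF} for reflectionless limit points of block Jacobi matrices on the set of full multiplicity. Like the argument of Breimesser-Pearson \cite{BP} on which \cite{Remac} is based, the last two papers work with transfer matrices. On a tube, infinitely many channels are closed at every energy, and a general manifold or an operator of infinite range has no transfer matrices to begin with. To my knowledge, Theorem \ref{Ttube} for $\dim Y\ge 1$, Theorem \ref{Tman}, and Theorem \ref{Tnonloc} and Corollary \ref{C1} for infinitely many channels are new. I do not obtain an analog of the Oracle Theorem of \cite{Remac}, and the method says nothing about $\R^d$, where $\mu$ is typically infinite.

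The idea is the following. Absolutely continuous spectrum lets us build a state $0\le\Gamma\le 1$ that is fed by a finite rank source and carries the current $\mu(E)/2\pi$ per unit energy to infinity. Far from the source, this state is stationary. The constraint $0\le\Gamma\le 1$ limits the current that can pass through a cut, and if the limit is attained, then $\Gamma$ must be the projection onto the outgoing waves. This projection is then a conserved quantity, which is a very strong restriction.

The ingredients have a long history. The link between positive commutators and absolutely continuous spectrum is due to Putnam \cite{Put} and Kato \cite{Kato}, and Voiculescu \cite{Voi} expressed $\int\mu$ through trace norms of commutators. The scattering theory of junctions goes back to Davies-Simon \cite{DavS}, and Lemma \ref{Lmax} below is a form of the Landauer-B\"uttiker formula \cite{AJPP}. Transport criteria for absolutely continuous spectrum of Jacobi matrices were given in \cite{BJLP}.

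Section 2 has the two basic lemmas. Theorems \ref{Ttube} and \ref{Tman} are proved in Sections 3 and 4. Section 5 deals with Theorem \ref{Tlim} and its corollary, and Theorem \ref{Tnonloc} is proved in Section 6.

\section{Steady currents}
We write $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert-Schmidt norms, and $|u\rangle\langle u|$ for the operator $f\mapsto\langle u,f\rangle u$. The first lemma produces the current.
\begin{Lemma}
\label{Lsource}
Let $H$ be self-adjoint, let $\varphi\ge 0$ be continuous, and let $\Lambda\in\N$. There are an operator $\Gamma$ and a finite rank operator $D\ge 0$ such that
\[
0\le\Gamma\le(\varphi\chi_{[-\Lambda,\Lambda]})(H),\qquad i[H,\Gamma]=D ,
\]
and, for all continuous $\psi$,
\begin{equation}
\label{trD}
\tr\psi(H)D=\frac{1}{2\pi}\int_{-\Lambda}^{\Lambda}\psi(E)\varphi(E)\min\{\mu(E),\Lambda\}\, dE .
\end{equation}
\end{Lemma}
\begin{proof}
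For $1\le l\le\Lambda$, let $u_l$ be the function $\varphi^{1/2}\chi_{[-\Lambda,\Lambda]}$, viewed as an element of the $l$th summand of \eqref{mult}. Put $u_l(t)=e^{-itH}u_l$ and
\[
D=\frac{1}{2\pi}\sum_l|u_l\rangle\langle u_l|,\qquad
\Gamma=\frac{1}{2\pi}\sum_l\int_0^{\infty}|u_l(t)\rangle\langle u_l(t)|\, dt .
\]
Then \eqref{trD} is clear. If $f$ has components $f_l$ in \eqref{mult}, then Plancherel's theorem gives
\[
\frac{1}{2\pi}\int_{-\infty}^{\infty}|\langle u_l(t),f\rangle|^2\, dt=\int|u_l(E)|^2|f_l(E)|^2\, dE .
\]
So the integral defining $\Gamma$ converges weakly and satisfies the stated bounds. Finally, differentiate
\[
e^{-isH}\Gamma e^{isH}=\Gamma-\int_0^se^{-itH}De^{itH}\, dt
\]
at $s=0$.
\end{proof}
The second lemma identifies $\tau$ as the largest current that a junction can sustain. Call $\Gamma$ a \textit{stationary state }if $0\le\Gamma\le 1$ and $[H,\Gamma]=0$.
\begin{Lemma}
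\label{Lmax}
Let $(H,P)$ be a junction. For every stationary state $\Gamma$, there is an integrable function $c\le\tau$ such that
\begin{equation}
\label{LB}
2\pi\tr\varphi(H)\Gamma j=\int\varphi(E)c(E)\, dE
\end{equation}
for all continuous $\varphi$. For a suitable $\Gamma$, we have $c=\tau$. In particular, $\tau\in L^1(\R)$.
\end{Lemma}
\begin{proof}
We first check that the singular subspace does not contribute to the trace; this is known \cite{HH,Voi}. That subspace is an orthogonal sum of reducing subspaces $L^2(\nu)$, with each $\nu$ supported by a compact Lebesgue null set. Since $\varphi(H)\Gamma j=i[H,\varphi(H)\Gamma P]$, the compression of this operator to $L^2(\nu)$ has the form $[H,B]$, with $B$ bounded. Cover the support of $\nu$ by finitely many disjoint intervals $I_l$ of total length $<\epsilon$, and let $F$ be the projection onto the span of the $\chi_{I_l}$. Then $\|[H,F]\|_1\le 2\epsilon$, and $F\to 1$ strongly as $\epsilon\to 0$. Thus
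\[
\tr[H,B]=\lim\tr F[H,B]=\lim\tr[F,H]B=0 .
\]

Now write the absolutely continuous part of $H$ as a direct integral. Let $j=\sum s_l|v_l\rangle\langle v_l|$, with $\|v_l\|=1$ and $\sum|s_l|<\infty$, and put
\[
j(E)=\sum s_l|v_l(E)\rangle\langle v_l(E)| ,
\]
where $v_l(E)$ represents $P_{ac}v_l$. Then $\int\|j(E)\|_1\, dE<\infty$, and \eqref{LB} holds with $c(E)=2\pi\tr\Gamma(E)j(E)$.

The strong limits of $e^{itH}Pe^{-itH}P_{ac}$ as $t\to\pm\infty$ are the projections $P_{\pm}=\Omega_{\pm}P\Omega_{\pm}^*$. If $f=P_{ac}f$ and $\|f(E)\|$ is bounded, then Plancherel's theorem, applied to each $v_l$, shows that
\begin{align*}
\langle f,(P_+-P_-)f\rangle & =\int_{-\infty}^{\infty}\langle e^{-itH}f,je^{-itH}f\rangle\, dt\\
& =2\pi\int\langle f(E),j(E)f(E)\rangle\, dE .
\end{align*}
So $2\pi j(E)=(P_+-P_-)(E)$, and this is unitarily equivalent to $P-S(E)PS(E)^*$. If two projections $A,B$ have a compact difference, then the positive eigenvalues of $A-B$ are the nonzero singular values of $A(1-B)$, with the same multiplicities; this can be read off from the normal form of a pair of projections \cite{Hal}. Here $A(1-B)=T(E)S(E)^*$. Therefore the positive part of $2\pi j(E)$ has trace $\tau(E)$. It follows that $c\le\tau$, with equality for $\Gamma=\chi_{(0,\infty)}(P_+-P_-)$.
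\end{proof}

\section{Proof of Theorem \ref{Ttube}}
Let $W=\lim V(\cdot+a_n,\cdot)$ be any limit point, and let $\overline{W}(x)$ be the average of $W(x,\cdot)$ over $Y$. The main step is to show that
\begin{equation}
\label{key}
\delta\|g\|^2\le\|g'\|^2-\int\overline{W}g^2\, dx
\end{equation}
for all real nonzero $g\in C_0^{\infty}(\R)$. Notice the sign: the absolutely continuous spectrum gives us a lower bound on the operator with potential $-\overline{W}$.

Normalize $\|g\|=1$, and put $g_a(x)=g(x-a)$, with $a$ so large that $g_a$ is supported in $(0,\infty)$. Let $p=-i\partial_x$ on $L^2(\R\times Y)$, let $p_+=\max\{p,0\}$, and put $B_a=p_+^{1/2}g_a$. We will use the following two term estimate, whose proof is postponed to the end of the section.
\begin{Lemma}
\label{Lheat}
As $\beta\to 0+$,
\[
\limsup_{n\to\infty}\|B_{a_n}e^{-\beta H/2}\|_2^2\le\frac{Z(\beta)}{4\pi}\left(\frac{1}{\beta}+\|g'\|^2-\int\overline{W}g^2\, dx+o(1)\right) .
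\]
\end{Lemma}
Take $\Gamma$, $D$ from Lemma \ref{Lsource}, with $\varphi(E)=e^{-\beta E}$, and let $\Pi=\chi_{[-\Lambda,\Lambda]}(H)$. The function $Q_a(x)=\int_x^{\infty}g_a^2$ has bounded support in $x\ge 0$ and the heat kernel is bounded, so $\Pi Q_a\Pi$ is trace class. Moreover, $-i[H,Q_a]=2g_apg_a$. Since $\Gamma=\Pi\Gamma\Pi$, $p\le p_+$, and $\Gamma\le e^{-\beta H}$, we obtain
\begin{align*}
\tr DQ_a & =-i\tr\Gamma[H\Pi,\Pi Q_a\Pi]=2\tr\Gamma^{1/2}g_apg_a\Gamma^{1/2}\\
& \le 2\|B_ae^{-\beta H/2}\|_2^2 .
\end{align*}
Send $a=a_n\to\infty$, so that $\tr DQ_a\to\tr D$, and then $\Lambda\to\infty$. By \eqref{trD} and Lemma \ref{Lheat},
\[
\frac{1}{Z(\beta)}\int\mu(E)e^{-\beta E}\, dE\le\frac{1}{\beta}+\|g'\|^2-\int\overline{W}g^2\, dx+o(1) .
\]
Since $\int N(E)e^{-\beta E}\, dE=Z(\beta)/\beta$, this proves \eqref{key}.

We now play off the two signs of the potential against each other, as in \cite{DKS1}. For smooth $u$ of compact support in $\R\times Y$, the translates $u(\cdot-a_n,\cdot)$ tend weakly to zero. Hence
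\[
\mathfrak q(u)\equiv\int_{\R\times Y}\left(|\nabla u|^2+(W-E_0)|u|^2\right)\ge 0 .
\]
For $u=g(x)$, this and \eqref{key} show that
\[
0\le\frac{\mathfrak q(g)}{\vol Y}\le 2\|g'\|^2-(\delta+E_0)\|g\|^2 .
\]
Take $g=g^{(L)}=\chi(x/L)$, where $\chi\in C_0^{\infty}(\R)$ equals $1$ near zero, and let $L\to\infty$. It follows that $\delta+E_0\le 0$. If equality holds, then $\mathfrak q(g^{(L)})\to 0$. By the Cauchy-Schwarz inequality for the nonnegative form $\mathfrak q$,
\[
\int(W-E_0)u=\lim_{L\to\infty}\mathfrak q(g^{(L)},u)=0
\]
for every test function $u$. So $W=E_0$ is the only limit point, and the theorem follows by weak $*$ compactness.\hfill$\square$

\begin{proof}[Proof of Lemma \ref{Lheat}]
Constants may depend on $g$, $Y$, $\|V\|_{\infty}$, but not on $a$ or $\beta\le 1/2$. We use two standard consequences of the heat kernel asymptotics on $Y$: $Z(\beta/2)\le CZ(\beta)$, and the probability density
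\[
\pi_{\beta}(y)=e^{\beta\Delta_Y}(y,y)/Z(\beta)
\]
converges in $L^1(Y)$ to $1/\vol Y$ as $\beta\to 0$.

\textit{Step 1: Only the first order in $V$ matters. }Let $H_{\lambda}=-\Delta+\lambda V$ for complex $|\lambda|\le 1/\beta$, and put $G=e^{-\beta H_{\lambda}/4}$. By the Dyson series, the kernel of $G$ is bounded in absolute value by $C$ times that of $e^{-\beta H_0/4}$. Thus
\[
\|g_aG\|_2^2+\|g_a'G\|_2^2\le C\beta^{-1/2}Z(\beta) .
\]
Also, $\|e^{-z\beta H_{\lambda}}\|\le e^{|z|\|V\|_{\infty}}$ for $\textrm{Re}\, z>0$, so $\|G\|\le C$ and, by Cauchy's estimate, $\|H_{\lambda}G\|\le C/\beta$. Since $H_0G^2=G(H_{\lambda}G)-\lambda VG^2$, we see that $\|g_aH_0G^2\|_2\le C\beta^{-1}\|g_aG\|_2$. Now the identity
\[
\|\nabla(g_au)\|^2=\textrm{Re}\,\langle g_au,g_aH_0u\rangle+\|g_a'u\|^2 ,
\]
summed over the images under $G^2$ of an orthonormal basis, gives $\|pg_aG^2\|_2^2\le C\beta^{-3/2}Z(\beta)$. Therefore
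\begin{equation}
\label{interp}
\|B_aG^2\|_2^2\le\|g_aG^2\|_2\|pg_aG^2\|_2\le CZ(\beta)/\beta .
\end{equation}
So the function
\[
\Phi(\lambda)=\tr\,(B_ae^{-\beta H_{\lambda}/2})(B_ae^{-\beta H_{\overline{\lambda}}/2})^*
\]
is holomorphic and bounded by $CZ(\beta)/\beta$ on $|\lambda|<1/\beta$. It follows that
\begin{equation}
\label{taylor}
\|B_ae^{-\beta H/2}\|_2^2=\Phi(1)=\Phi(0)+\Phi'(0)+O(\beta Z(\beta)) .
\end{equation}

\textit{Step 2: The limit $n\to\infty$. }Let $h$ be the Dirichlet Laplacian on $(0,\infty)$, and let $X_a(s)=p_+^{1/2}g_ae^{-sh}$, now acting on functions of $x$ only. Use Duhamel's formula, and take the trace over the eigenfunctions of $\Delta_Y$ first. This gives
\begin{align*}
\Phi(0) & =Z(\beta)\|X_a(\beta/2)\|_2^2,\\
\Phi'(0) & =-Z(\beta)\int_0^{\beta}\tr X_a(s)v_{\beta}X_a(\beta-s)^*\, ds ,
\end{align*}
where $v_{\beta}(x)=\int_YV(x,y)\pi_{\beta}(y)\, dy$. As in \eqref{interp}, $\|X_a(s)\|_2^2\le C/s$. The kernel of $e^{-sh}$ is a Gaussian minus its reflection, so, after a translation by $a$, $X_a(s)$ converges in Hilbert-Schmidt norm to $X(s)=p_+^{1/2}ge^{-sp^2}$. Also, $v_{\beta}(\cdot+a_n)$ converges in the weak $*$ sense to $w_{\beta}=\int_YW\pi_{\beta}\, dy$. By dominated convergence,
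\begin{equation}
\label{limn}
\frac{\Phi(0)+\Phi'(0)}{Z(\beta)}\to\|X(\beta/2)\|_2^2-I_{\beta} ,
\end{equation}
where
\[
I_{\beta}=\int_0^{\beta}\tr X(s)w_{\beta}X(\beta-s)^*\, ds .
\]

\textit{Step 3: The limit $\beta\to 0$. }The function $|\widehat{g}|^2$ is even and has integral $1$, and
\[
\tfrac12\left((k+\eta)_++(k-\eta)_+\right)=k_++\tfrac12(|\eta|-|k|)_+ .
\]
Hence
\begin{equation}
\label{free}
\begin{split}
\|X(\beta/2)\|_2^2 & =\frac{1}{2\pi}\iint(k+\eta)_+e^{-\beta k^2}|\widehat{g}(\eta)|^2\, dk\, d\eta\\
& \le\frac{1}{4\pi}\left(\frac{1}{\beta}+\|g'\|^2\right) .
\end{split}
\end{equation}
Next, let $A_s=p_+^{1/2}e^{-sp^2}$. Since $|(k+\eta)_+^{1/2}-k_+^{1/2}|\le|\eta|^{1/2}$, we have $\|X(s)-gA_s\|_2\le Cs^{-1/4}$, while $\|gA_s\|_2\le Cs^{-1/2}$. So replacing $X(s)$ by $gA_s$ changes $I_{\beta}$ by $O(\beta^{1/4})$. If $f_s$ denotes the convolution kernel of $A_s$, then
\[
I_{\beta}=\iint g(x)^2\kappa_{\beta}(x-x')w_{\beta}(x')\, dx\, dx'+O(\beta^{1/4}) ,
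\]
with $\kappa_{\beta}=\int_0^{\beta}f_s\overline{f_{\beta-s}}\, ds$. By scaling, $\kappa_{\beta}(x)=\beta^{-1/2}\kappa_1(\beta^{-1/2}x)$. Moreover, $\kappa_1\in L^1$ because $\|f_s\|\le Cs^{-1/2}$, and
\[
\int\kappa_1=\frac{1}{2\pi}\int_0^{\infty}ke^{-k^2}\, dk=\frac{1}{4\pi} .
\]
Since $\|w_{\beta}-\overline{W}\|_{\infty}\to 0$, we conclude that $I_{\beta}\to\frac{1}{4\pi}\int\overline{W}g^2$. Combine this with \eqref{taylor}, \eqref{limn}, \eqref{free}.
\end{proof}

\section{Proof of Theorem \ref{Tman}}
We need some standard facts about bounded geometry. Every sequence $(M,y_n)$ has a subsequence that converges in the pointed $C^{\infty}$ sense to a complete connected manifold of bounded geometry \cite{Pet}. Balls of a fixed radius have volumes that are bounded below. Finally, in normal coordinates, $h^de^{-h^2H}(y,y')$ is bounded together with all its derivatives $(h\partial_y)^k(h\partial_{y'})^l$, uniformly on $M$ and in $h\le 1$, and it is uniformly asymptotic to $(4\pi)^{-d/2}e^{-\dist(y,y')^2/4h^2}$ as $h\to 0$ when $\dist(y,y')=O(h)$. See \cite{CGT,CLY}.

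Apply Lemma \ref{Lsource} with $\varphi(E)=e^{-h^2E}$. We can write $\Gamma=e^{-h^2H/2}Be^{-h^2H/2}$ with $0\le B\le 1$. So, by the Cauchy-Schwarz inequality, $\Gamma$ has a smooth kernel that obeys the same derivative bounds as the heat kernel. Consider the vector field
\[
\mathcal J(y)=2\,\textrm{Im}\,\nabla_y\Gamma(y,y')\big|_{y'=y} .
\]
On the diagonal, the equation $i[H,\Gamma]=D$ reads $\textrm{div}\,\mathcal J(y)=D(y,y)$. Therefore
\begin{equation}
\label{div}
-\int\mathcal J\cdot\nabla Q=\tr DQ
\end{equation}
for all Lipschitz functions $Q$ of compact support. Put
\[
c_d=(2\pi)^{-d}\int_{\R^d}2(\xi_1)_+e^{-|\xi|^2}\, d\xi=\frac{1}{2\pi}(4\pi)^{-(d-1)/2} .
\]
By \eqref{trD} and the definition of $\alpha$, there is a sequence of parameters $(h,\Lambda)$, with $h\to 0$, along which $h^{d+1}\tr D/c_d\to\alpha$. Now let any sequence $R_n\to\infty$ be given. By running through these parameters sufficiently slowly, we obtain $h_n\to 0$, $\Gamma_n$, $D_n$, $\mathcal J_n$ with
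\begin{equation}
\label{slow}
h_n^{d+1}\tr D_n/c_d\to\alpha,\qquad\tr D_n\chi_{\{r\ge R_n/2\}}\to 0 .
\end{equation}
The functions
\[
e_n=1-c_d^{-1}h_n^{d+1}\mathcal J_n\cdot\nabla r
\]
are uniformly bounded. They measure how far the outward current falls short of its largest possible value. For fixed $s<t$, let $S_n=\{R_n+s<r<R_n+t\}$. If we apply \eqref{div} to the function of $r$ that decreases linearly from $1$ to $0$ across $S_n$, then \eqref{slow} gives
\begin{equation}
\label{budget}
\vol S_n-\int_{S_n}e_n\to(t-s)\alpha .
\end{equation}
The rest of the argument rests on two lemmas, which will be proved afterwards.
\begin{Lemma}
\label{Lwig}
Suppose that $r(y_n)-R_n$ is bounded and $(M,y_n)$ converges to $(M',y')$. Along a subsequence, $r-R_n$ converges locally uniformly to a function $b$ on $M'$, and $e_n$ converges locally in the weak $*$ sense to a function $e$. Moreover:

(a) $b$ is $1$-Lipschitz, and from every point there starts a unit speed geodesic ray along which $b$ decreases at rate $1$;

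(b) $e\ge 0$;

(c) if $e=0$ almost everywhere, then $b$ is monotone along every geodesic.
\end{Lemma}
\begin{Lemma}
\label{Lsplit}
Let $b$ be a function on a complete manifold that has property (a) and is monotone along every geodesic. Then $b$ is smooth, and $\nabla b$ is a parallel unit vector field.
\end{Lemma}
By (a), $|\nabla b|=1$ almost everywhere, so the level sets of $b$ are null sets. Thus the characteristic functions of the $S_n$ converge almost everywhere in Lemma \ref{Lwig}.

Suppose now that, for some $0<\epsilon<t-s$, the shells $\{R_n+s-\epsilon<r<R_n+t\}$ have bounded volume. Then a $2\epsilon$-separated subset of $\{r=R_n+s\}$ has a bounded number of points. Every point of $S_n$ is within distance $t-s$ of this sphere, so $S_n$ is covered by a bounded number of balls of a fixed radius. Take a uniformly Lipschitz partition of unity subordinate to the doubled balls, and apply Lemma \ref{Lwig}(b) at each center, passing to subsequences as needed. This shows that
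\begin{equation}
\label{pos}
\liminf_{n\to\infty}\int_{S_n}\chi_ne_n\ge 0
\end{equation}
for every sequence of uniformly Lipschitz functions $0\le\chi_n\le 1$.

To prove the inequality of the theorem, we may assume that $A(R_n)\to\liminf A(R)<\infty$. Take $s=\epsilon<1/2$, $t=1$, $\chi_n=1$. Then \eqref{budget} and \eqref{pos} give $(1-\epsilon)\alpha\le\lim A(R_n)$, and $\epsilon$ is arbitrary.

Next, let $(M,x_n)\to(M',x')$, put $R_n=r(x_n)$, and assume that
\begin{equation}
\label{tight}
A(R_n+k)\to\alpha<\infty\quad\textrm{for all }k\in\Z .
\end{equation}
Let $0\le\chi\le 1$ be a test function on $M'$, and let $\chi_n$ be the corresponding functions on $M$. They are supported in $S_n$ if $t=-s$ is a large integer. By \eqref{budget} and \eqref{tight}, $\int_{S_n}e_n\to 0$. So \eqref{pos}, applied to $1-\chi_n$, shows that $\int\chi e\le 0$. Hence $e=0$. By the two lemmas, $\nabla b$ is parallel, and its flow identifies $M'$ with the product of $\R$ and $Y=\{b=0\}$. The volume of $\{|b|<1\}$ is at most $2\alpha$, so $Y$ has finite volume and bounded geometry and is therefore compact.

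Condition \eqref{tight} certainly holds if $A(R)\to\alpha$. If only $\vol\{r<R\}/R\to\alpha$, then the Ces\`aro means of $A$ tend to $\alpha$. Since $\liminf A\ge\alpha$, those of $|A-\alpha|$ tend to zero, and then so do those of
\[
\sum_{k\in\Z}2^{-|k|}\min\{1,|A(R+k)-\alpha|\} .
\]
This function thus tends to zero outside a set of density zero, and we again obtain \eqref{tight}.\hfill$\square$

\begin{proof}[Proof of Lemma \ref{Lwig}]
The existence of the limits follows from compactness, and the rays in (a) are limits of minimizing geodesics to the point from which $r$ is measured. Since $\nabla r\to\nabla b$ weakly and both are unit vector fields almost everywhere, this convergence is in fact strong in $L^2_{loc}$.

We now run the usual Wigner function argument \cite{LP} in a coordinate patch of $M'$. The metrics $g_n$ of $M$ converge to $g$ in $C^{\infty}$ there. Let $\rho_n=(\det g_n)^{1/2}$, and use a tilde to indicate that an operator has been conjugated by $\rho_n^{1/2}$, so that kernels refer to Lebesgue measure. Then $\widetilde{H}=-\partial_ig_n^{ij}\partial_j+q_n$, with uniformly bounded smooth $q_n$. Write $h=h_n$, and put
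\[
k_n(x,z)=h^d\,\widetilde{\Gamma}_n(x+hz/2,x-hz/2) .
\]
These functions and each of their $z$-derivatives are uniformly bounded. So, along a subsequence, $\partial_z^lk_n(\cdot,z)\to\partial_z^lk(\cdot,z)$ locally in the weak $*$ sense, for all $l$ and locally uniformly in $z\in\R^d$. The same procedure, applied to the heat kernel, produces the limit
\[
k_0(x,z)=(2\pi)^{-d}\int e^{iz\cdot\xi}e^{-|\xi|^2}\, d\xi,\qquad|\xi|^2=g^{ij}(x)\xi_i\xi_j .
\]
Since $\Gamma_n\ge 0$, we have $\sum\overline{c_l}c_m\widetilde{\Gamma}_n(x+hz_l,x+hz_m)\ge 0$. Integrating against a nonnegative test function of $x$ and passing to the limit, we see that $k(x,\cdot)$ is a positive definite function for almost every $x$. The same is true of $k_0-k$, because $\Gamma_n\le e^{-h^2H}$. By Bochner's theorem,
\[
k(x,z)=(2\pi)^{-d}\int e^{iz\cdot\xi}w(x,\xi)\, d\xi,\qquad 0\le w\le e^{-|\xi|^2} .
\]
We have $h^{d+1}\mathcal J_n^i=2\rho_n^{-1}g_n^{ij}\,\textrm{Im}\,\partial_{z_j}k_n(x,0)$. Thus, with $\rho=(\det g)^{1/2}$,
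\[
e(x)=1-\frac{1}{c_d(2\pi)^d\rho(x)}\int 2\langle\xi,db(x)\rangle w(x,\xi)\, d\xi .
\]
By the definition of $c_d$, this is nonnegative, which proves (b). It vanishes only if
\begin{equation}
\label{bath}
w(x,\xi)=\chi_{\{\langle\xi,db(x)\rangle>0\}}e^{-|\xi|^2}
\end{equation}
for almost every $\xi$.

Next, consider the kernel equation $(\widetilde{H}_y-\widetilde{H}_{y'})\widetilde{\Gamma}_n=-i\widetilde{D}_n$. Multiply it by $h^{d+1}$, and substitute $y=x+hz/2$, $y'=x-hz/2$. Since $2|D_n(y,y')|\le D_n(y,y)+D_n(y',y')$, the right-hand side tends to zero in $L^1_{loc}(dx\, dz)$, by \eqref{slow}. On the left, $\partial_y=\frac12\partial_x+h^{-1}\partial_z$ and $\partial_{y'}=\frac12\partial_x-h^{-1}\partial_z$, and the coefficients of $h(\widetilde{H}_y-\widetilde{H}_{y'})$ converge in $C^{\infty}_{loc}$. In the limit, we obtain
\[
\left(\partial_{z_i}z_l(\partial_lg^{ij})\partial_{z_j}+g^{ij}\partial_{z_i}\partial_{x_j}+\partial_{x_i}g^{ij}\partial_{z_j}\right)k=0
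\]
in the sense of distributions. After a Fourier transform in $z$, this is Liouville's equation
\[
2g^{ij}\xi_i\,\partial_{x_j}w-(\partial_lg^{ij})\xi_i\xi_j\,\partial_{\xi_l}w=0 .
\]

Now assume that $e=0$. Then the right-hand side of \eqref{bath}, which is defined on all of $T^*M'$, solves Liouville's equation in every patch. It is therefore invariant under the geodesic flow, up to null sets. By Fubini's theorem, almost every geodesic $\gamma$ has the property that either $(b\circ\gamma)'>0$ almost everywhere or $(b\circ\gamma)'\le 0$ almost everywhere. So $b$ is monotone along almost every geodesic and then, by continuity, along all of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lsplit}]
Fix $x$, and let $v$ be a unit vector with $b(\exp_x(-sv))=b(x)-s$ for $s\ge 0$. For small fixed $s>0$,
\begin{equation}
\label{barrier}
b(y)\le b(x)-s+\dist(y,\exp_x(-sv)) .
\end{equation}
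The right-hand side is smooth near $x$, and at $x$ it has value $b(x)$ and gradient $v$. So if $\langle u,v\rangle<0$, then $b(\exp_xtu)<b(x)$ for small $t>0$. By monotonicity, $b(\exp_xtu)$ is then nonincreasing on $\R$. By continuity, it is constant if $u\perp v$.

Thus the hypersurface $\Sigma=\exp_x(v^{\perp})$ divides a small ball about $x$ into a lower half, where $b<b(x)$, and an upper half, where $b\ge b(x)$, and $b=b(x)$ on $\Sigma$. Let $y$ be in the upper half and close to $x$. If we follow a descending ray from $y$ for slightly more than the time $b(y)-b(x)$, then we must cross $\Sigma$. Hence $\dist(y,\Sigma)\le b(y)-b(x)$, and the opposite inequality holds because $b$ is $1$-Lipschitz. On the other hand, a descending ray that starts on $\Sigma$ is normal to $\Sigma$, by \eqref{barrier} at its starting point. These rays fill the lower half near $x$.

We have shown that $b-b(x)$ is the signed distance from $\Sigma$ near $x$. So $b$ is smooth and $|\nabla b|=1$, which implies that $\textrm{Hess}\, b(\nabla b,\cdot)=0$. The Hessian also vanishes on $v^{\perp}$, since $b$ is constant along the geodesics in these directions.
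\end{proof}

\section{Limits at infinity}
We will repeatedly use that $\tr A_nB\to\tr AB$ if $B$ is trace class and $A_n\to A$ in the weak operator topology.
\begin{proof}[Proof of Theorem \ref{Tlim}]
(a) Let $\Gamma_n$ be stationary states for $H_n$ with $c=\tau_n$ in Lemma \ref{Lmax}. Pass to a subsequence on which $\Gamma_n\to\Gamma$ weakly. Then $\Gamma$ is a stationary state for $H$, and $\varphi(H_n)\Gamma_n\to\varphi(H)\Gamma$ weakly for continuous $\varphi$. If $\varphi\ge 0$, then Fatou's lemma and Lemma \ref{Lmax} give
\[
\int\varphi\liminf\tau_n\le\lim 2\pi\tr\varphi(H_n)\Gamma_nj_n=2\pi\tr\varphi(H)\Gamma j\le\int\varphi\tau .
\]

(b) Take $\Gamma$, $D$ from Lemma \ref{Lsource}, with $\varphi=1$ and $\Lambda>\|H\|$, and pass to a subsequence on which $J_n^*\Gamma J_n\to\Gamma'$ weakly. Since $D$ has finite rank, $J_n^*DJ_n\to 0$ weakly. So condition (2) of Definition \ref{D2} shows that $\Gamma'$ commutes with $H'$. It also shows that $J_n^*\psi(H)\Gamma J_n\to\psi(H')\Gamma'$ weakly, for every polynomial $\psi$. By condition (1),
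\begin{equation}
\label{flux}
\tr\psi(H)\Gamma\, i[H,1-Q_n]=\tr\psi(H)DQ_n\to\tr\psi(H)D .
\end{equation}
By condition (3), the left-hand side converges to $\tr\psi(H')\Gamma'j'$. Compare \eqref{trD} and \eqref{LB}: the function $c$ of the stationary state $\Gamma'$ has the same moments as $\min\{\mu,\Lambda\}$, and both have compact support. Thus $\min\{\mu,\Lambda\}=c\le\tau'$. Now let $\Lambda\to\infty$. The remaining statements follow from Proposition \ref{P1}, since $\tau'$ is finite almost everywhere.
\end{proof}
\begin{proof}[Proof of Corollary \ref{C1}]
In both cases, let $Q_n$ be the projection onto $[0,a_n)$, and let $J_n$ be translation by $a_n$, followed by restriction to the half line or half tube. For \eqref{nonloc}, it is clear that $(K+W,P)$ is a limit at infinity of $H$; the operator in condition (3) is actually zero.

For \eqref{tube}, we check that $(e^{-H'},P)$, with $H'=-\Delta+W$ and $P=\chi_{\{x>0\}}$, is a limit at infinity of $e^{-H}$. Put $G_t^{(n)}=J_n^*e^{-tH}J_n$ and $G_t=e^{-tH'}$. The kernels of these operators are bounded by $C_te^{-(x-x')^2/4t}$. The kernel of $G_t^{(n)}$ converges pointwise to that of $G_t$. Indeed, the $k$th term of the Dyson series pairs the $k$-fold tensor power of the translated potential, which converges in the weak $*$ sense, with a product of free heat kernels, which converges in $L^1$. It follows that $G_1^{(n)}\to G_1$ strongly, and this gives (2).

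Let $\chi_l$ be the characteristic function of $[l,l+1)\times Y$, and write
\[
PG_1^{(n)}P^{\perp}=\sum_{l\in\Z}\left(PG_{1/2}^{(n)}\chi_l\right)\left(\chi_lG_{1/2}^{(n)}P^{\perp}\right) .
\]
Each factor converges in Hilbert-Schmidt norm, and the product of the two norms is $O(e^{-cl^2})$, uniformly in $n$. So the sum converges in trace norm to $PG_1P^{\perp}$, which gives (3). The same factorization shows that $Q_ne^{-H}$ is trace class.

Let $G_t^D$ be the semigroup of $H'$ with a Dirichlet condition at $x=0$. By the Feynman-Kac formula and the reflection principle, the kernel of $G_t-G_t^D$ is bounded by $C_te^{-(|x|+|x'|)^2/4t}$. Inserting the $\chi_l$ into
\[
G_1-G_1^D=G_{1/2}(G_{1/2}-G_{1/2}^D)+(G_{1/2}-G_{1/2}^D)G_{1/2}^D ,
\]
we see that this difference is trace class. So, by the Kato-Rosenblum theorem, the multiplicities $\mu'_{\pm}$ of the junction are those of the Dirichlet half tubes, up to the change of variable $E\mapsto e^{-E}$. The first claim now follows from Theorem \ref{Tlim}(b).

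In a minimal family, every member is a limit point of every member, both at $+\infty$ and at $-\infty$. So all the inequalities between the multiplicities are equalities, and the reflection matrices vanish.
\end{proof}

\section{Proof of Theorem \ref{Tnonloc}}
We identify a bounded function $\gamma(\theta)$ with the operator on $\ell^2(\Z)$ that has the matrix $(\gamma_{n-l})$. The current $j=i[K,P]$ does not involve the potential. The functional $\gamma\mapsto\tr\gamma j$ is weak $*$ continuous on $L^{\infty}$, and it takes the value $is\omega_{-s}$ at $\gamma=e^{is\theta}$. Therefore
\begin{equation}
\label{sym}
\tr\gamma j=\frac{1}{2\pi}\int_0^{2\pi}\gamma v\, d\theta,\qquad v=-\omega' .
\end{equation}
Write $v=v_+-v_-$, and put
\[
I=\frac{1}{2\pi}\int_0^{2\pi}v_+\, d\theta=\frac{1}{4\pi}\int_0^{2\pi}|\omega'|\, d\theta .
\]
Take $\Gamma$, $D$ from Lemma \ref{Lsource}, with $\varphi=1$ and $\Lambda>\|H\|$, extend $\Gamma$ by zero to $\ell^2(\Z)$, and let $\Gamma_n$ be its translate by $n$ sites to the left. By \eqref{flux}, $\tr\Gamma_nj\to\tr D$. Any weak limit point of the Ces\`aro means of the $\Gamma_n$ commutes with the shift, so it is a function $0\le\gamma\le 1$. By \eqref{sym}, $\tr D=\tr\gamma j\le I$. Letting $\Lambda\to\infty$, we obtain $\int\mu\le 2\pi I$, which is \eqref{DS}.

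Now impose the additional assumptions on $\omega$, and let $\Pi=\chi_{\{v>0\}}$. The indices of the nonzero Fourier coefficients of $\Pi$ generate the group $q\Z$. So a potential commutes with $\Pi$ precisely if it is $q$-periodic. For such a potential, $\Pi$ is a stationary state with $\tr\Pi j=I$. Lemma \ref{Lmax} and Proposition \ref{P1} then give $\int\mu\ge\int\tau\ge 2\pi I$, so we have equality in \eqref{DS}.

Conversely, suppose that $\int\mu=2\pi I$, and let $W$ be a limit point of $V$. By Theorem \ref{Tlim}(b) and Lemma \ref{Lmax}, the operator $H'=K+W$ has a stationary state $\Gamma'$ with $\tr\Gamma'j\ge I$. We will show that $\Gamma'=\Pi$.

Fix a real $\chi\in C_0^{\infty}(-1,1)$ with $\chi(0)=1$, and put
\[
f(x)=\int_{-\infty}^x\chi^2,\qquad F(n)=Lf(n/L),\qquad g(n)=\chi(n/L) .
\]
\begin{Lemma}
\label{Lcomm}
$\|\,i[K,F]-gvg\|_1\to 0$ as $L\to\infty$.
\end{Lemma}
Assume this for the moment. The operator $F-L\|\chi\|^2P$ has finite rank and $\Gamma'$ commutes with $H'$, so
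\[
\tr\Gamma'\, i[K,F]=L\|\chi\|^2\tr\Gamma'j\ge L\|\chi\|^2I .
\]
On the other hand, by the Poisson summation formula,
\[
\tr gv_+g=I\sum g(n)^2=L\|\chi\|^2I+o(1) .
\]
Hence, by the lemma,
\begin{align*}
\|v_+^{1/2}g(1-\Gamma')^{1/2}\|_2^2+\|v_-^{1/2}g\Gamma'^{1/2}\|_2^2 & =\tr gv_+g-\tr\Gamma'gvg\\
& \le o(1) .
\end{align*}
Since $g\to 1$ strongly, it follows that $v_+(1-\Gamma')=0$ and $v_-\Gamma'=0$. As $v\not=0$ almost everywhere, this says that $\Gamma'=\Pi$. So $\Pi$ commutes with $K+W$, and thus with $W$, and $W$ is $q$-periodic.

If $q=1$, then $W$ is a constant $c$. Let $\mu_0$ be the multiplicity of $PKP$. By Corollary \ref{C1}, $\mu\le\mu_0(\cdot-c)$, and both sides have the integral $2\pi I>0$. So they are equal, and this determines $c$. Thus $V$ has only one limit point, and $V(n)\to c$.\hfill$\square$

\begin{proof}[Proof of Lemma \ref{Lcomm}]
The operator in question has the matrix elements $i(n-l)^2\omega_{n-l}M_L(n,l)$, where $M_L(n,l)=L^{-1}\Phi(n/L,l/L)$ and
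\[
\Phi(x,y)=\frac{f(y)-f(x)-(y-x)\chi(x)\chi(y)}{(y-x)^2} .
\]
The numerator vanishes to third order on the diagonal, so $\Phi$ is smooth and $\Phi(x,x)=0$. If $\omega$ is a trigonometric polynomial, then the matrix has $O(L)$ nonzero entries, each of size $O(L^{-2})$, and the claim follows. In general,
\[
(n-l)^2\omega_{n-l}=-\frac{1}{2\pi}\int_0^{2\pi}\omega''(\theta)e^{-i(n-l)\theta}\, d\theta ,
\]
so the matrix is a superposition of unitary conjugates of $M_L$, and its trace norm is at most $\|\omega''\|_{L^1}\|M_L\|_1$. By approximation, it is now enough to bound $\|M_L\|_1$ uniformly in $L\ge 1$.

If $\Psi\in C_0^{\infty}(\R^2)$, then the matrices $m^{-1}\Psi(n/m,l/m)$, $m\ge 1$, are bounded in trace norm. To see this, expand $\Psi$ in a Fourier series on a large square, and multiply by a cutoff function of product form; each term has rank one. Now take a partition of unity $1=\zeta_0+\sum_{s\ge 1}\zeta(2^{-s}\cdot)$ on $\R^2$, with $\zeta_0,\zeta\in C_0^{\infty}$ and $\zeta$ supported in $|(x,y)|\ge 10$. The observation just made takes care of $\zeta_0\Phi$. If $|(x,y)|\ge 10$, then $\chi(x)\chi(y)=0$, and $f(x)=f(y)$ unless $|x-y|\ge|(x,y)|/2$. Therefore
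\[
\zeta(2^{-s}x,2^{-s}y)\Phi(x,y)=(f(y)-f(x))\,4^{-s}\Psi(2^{-s}x,2^{-s}y) ,
\]
with a fixed $\Psi\in C_0^{\infty}(\R^2)$. The corresponding part of $M_L$ is $2^{-s}$ times the commutator of a bounded diagonal matrix with a matrix of the above type, where $m=2^sL$. Summing over $s$ completes the proof.
\end{proof}

\end{document}
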